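# Higher systoles of congruence complex hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the principal congruence covers of inert prime level of a compact arithmetic complex hyperbolic manifold of simplest type. We determine the order of growth of their systoles in roughly the top quarter of the degrees. This answers a question of Gromov in that range. In degree $2k$ the systole is comparable to the volume of a totally geodesic complex cycle. In degree $2k-1$ it has the same order as in degree $2k$, provided the base has positive first Betti number.

**Contents.** 1. Introduction. 2. Unitary groups. 3. Automorphic spectrum. 4. Dual polar graphs. 5. Representations of small rank. 6. Growth of stationary varifolds. 7. Systoles of congruence covers.

## 1. Introduction

Let $E$ be a CM quadratic extension of a totally real field $F\neq\mathbf Q$. Let $V$ be a Hermitian space over $E$ of dimension $N=n+1$, of signature $(n,1)$ at one real place $v_0$ and definite at the others. The symmetric space of $G=\mathrm U(V)$ is the complex hyperbolic space $\mathbf B$ of complex dimension $n$, with sectional curvature in $[-4,-1]$. A neat compact open subgroup $K\subset G(\mathbf A_f)$ defines a lattice $\Gamma=G(F)\cap K$ and a closed manifold $M=\Gamma\backslash\mathbf B$.

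Call a prime $\mathfrak p$ of $F$ *admissible* if it is odd and inert in $E$, and if $K=K^{\mathfrak p}\,\mathrm U(\Lambda)$ for a self-dual lattice $\Lambda\subset V_{\mathfrak p}$. Almost all inert primes are admissible. Let $q$ be the norm of $\mathfrak p$, and let $M_{\mathfrak p}\to M$ be the principal congruence cover of level $\mathfrak p$. By neatness and strong approximation its deck group is $\mathrm{SU}_N(\mathbf F_q)$, so
$$\operatorname{vol}(M_{\mathfrak p})\asymp q^{n(n+2)}.$$

The systole $\operatorname{sys}_D$ is the infimum of the volumes of the $D$-cycles that are non-zero in integral homology. Gromov [Gr] raised the following problem for arithmetic locally symmetric spaces; see also [BW].

**1.1. Problem.** *How does $\operatorname{sys}_D$ grow along congruence covers?*

Belolipetsky and Weinberger [BW] proved that in degrees above the real rank the growth is at least a power of the volume. In rank one, bounds of this kind come from applying Anderson's monotonicity formula [An] in an embedded ball, as Guth and Lubotzky do in [GL]. For $M_{\mathfrak p}$ this gives $q^{O(n)}$, which is a power $O(1/n)$ of the volume. We find the exact exponent for large $D$.

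**1.2. Theorem.** *Let $D<2n$ and $k=\lceil D/2\rceil$, and suppose that $k\ge 3(n+1)/4$. If $D$ is odd, suppose also that $b_1(M)>0$. Then, as $\mathfrak p$ runs over the admissible primes,*
$$\operatorname{sys}_D(M_{\mathfrak p})\asymp \operatorname{vol}(M_{\mathfrak p})^{\frac{k(k+2)}{n(n+2)}}.$$
*The implied constants depend only on $M$.*

By a theorem of Kazhdan [Ka], $b_1(M)>0$ once $K$ is small enough. The exponent is always larger than $9/16$. Note that $\mathbf B$ has no totally geodesic submanifold of odd dimension in this range. The lower degrees and the split primes remain open.

The lower bound has nothing to do with homology.

**1.3. Theorem.** *Let $D<2n$ and $k=\lceil D/2\rceil\ge 3(n+1)/4$. There is $c=c(M)>0$ such that, for every admissible $\mathfrak p$, every non-zero stationary integral $D$-varifold in $M_{\mathfrak p}$ has mass at least $c\,q^{k(k+2)}$.*

This applies to closed minimal submanifolds, to systoles with coefficients in any $\mathbf Z/m$, and to algebraic subvarieties. For the last of these, the estimate of Hwang and To [HT] in terms of the injectivity radius again gives only $q^{O(n)}$.

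**1.4. Corollary.** *For $3(n+1)/4\le k<n$, the least canonical degree of a $k$-dimensional subvariety of $M_{\mathfrak p}$ is $\asymp q^{k(k+2)}$.*

In real codimension one there is no restriction on the level.

**1.5. Theorem.** *Let $n\geq3$. There is $c(n)>0$ such that, for all $E$, $V$ and $K$ as above, every non-zero stationary integral $(2n-1)$-varifold in $M$ has mass at least $c(n)\operatorname{vol}(M)$.*

*Remark.* Frączyk and Lowe [FL] proved a linear bound of this kind for octonionic hyperbolic manifolds, in codimensions one and two. They point out that it fails for general complex hyperbolic manifolds.

**1.6. The arguments.** The idea of comparing the growth of a minimal submanifold with the decay of matrix coefficients is from [FL]. In odd degree the two exponents coincide here, and we have to use the error term in the monotonicity formula. The result (§6) is that a fixed proportion of a stationary varifold is carried by the first few eigenspaces of the Laplacian.

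Those eigenspaces consist of theta lifts (§3), so the deck group acts on them through small representations (§2). Finally, matrix coefficients of small representations cannot concentrate on small sets (§§4–5). This last statement is related to the level inequalities of [KMS] and [EKL], but we need the exact power of $q$.

We use the endoscopic classification for unitary groups. Its last missing ingredients are supplied by the preprints [AGIKMS] and [HD].

## 2. Unitary groups

**2.1. Notation.** From now on $j=n-k$. The hypothesis $k\ge3(n+1)/4$ reads
$$N\ge 4j+4.$$
Up to the end of §6, the letters $c$ and $C$ denote positive constants depending only on $n$.

**2.2. Rank.** Let $\bar V=\Lambda/\mathfrak p\Lambda$. It is a Hermitian space over $\mathbf F_{q^2}$, and we write $U$ and $SU$ for its unitary and special unitary groups. The Weil representation $\omega$ of $U$ has character
$$g\mapsto(-1)^N(-q)^{\dim\ker(g-1)};$$
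see [Ge]. Thus $\omega$ is self-dual, and $\omega^{\otimes 2r}$ is the permutation representation $\mathbf C[\bar V^r]$.

We say that an irreducible representation of $SU$ has *rank at most $m$* if it occurs in $\omega^{\otimes r}$ for some $0\le r\le m$. This is the tensor rank of Gurevich and Howe [GH].

Let $J=\mathrm{SU}(\Lambda)$, and let $J_1$ be the kernel of $J\to SU$. The next lemma is an application of the lattice model of the Weil representation [MVW].

**2.3. Lemma.** *Let $W$ be a skew-Hermitian space over $E_{\mathfrak p}$ of dimension $m\le N-2$. Let $\Omega$ be the Weil representation of $\mathrm{SU}(V_{\mathfrak p})$ attached to $W$. Every irreducible constituent of $\Omega^{J_1}$ has rank at most $m$.*

*Proof.* After rescaling $W$, we may assume that the additive character $\psi$ is unramified. Write $W$ as the sum of $a$ hyperbolic planes and an anisotropic space $W_0$. Then $\Omega=\mathcal S(V_{\mathfrak p}^a,\Omega_0)$, where $\Omega_0$ is attached to $W_0$.

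Let $\rho\subset\Omega^{J_1}$ be irreducible. Evaluation at a suitable $x\in V_{\mathfrak p}^a$ gives a non-zero map $\rho\to\Omega_0$ which is equivariant for the stabilizer $J_x$. Its image is fixed by $J_1\cap J_x$.

Let $X$ be the span of the coordinates of $x$, and put $\Lambda'=\Lambda\cap X^\perp$. The form on the reduction of $\Lambda'$ has rank at least $N-2a\ge2$. So $\Lambda'$ splits off a unimodular hyperbolic plane, and is therefore spanned by isotropic vectors.

Since $W_0$ is anisotropic, the set $B=\{y:\langle y,y\rangle\text{ is integral}\}$ is a lattice. Its dual is $B^\vee=\{y:\langle y,y\rangle\in\mathfrak p^{-1}\}$, and $\mathfrak pB^\vee\subset B\subset B^\vee$.

Let $u\in\Lambda'$ be non-zero and isotropic. In the mixed model of $\Omega_0$ attached to $u$, vectors are functions of $y\in W_0$. Up to unit factors in the argument of $\psi$:

- the transvection $v\mapsto v+\lambda(v,u)u$, with $\lambda$ of trace zero, acts by $\psi(\lambda\langle y,y\rangle)$;
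- the element $u\otimes b$ of the Heisenberg group acts by $\psi(\operatorname{Tr}\langle y,b\rangle)$.

The transvections with $\lambda\in\mathfrak p$ lie in $J_1\cap J_x$. A vector fixed by them is supported in $B^\vee$, so it is fixed by $u\otimes B$. Hence the image of $\rho$ is fixed by $\Lambda'\otimes B$.

Put $\Omega_{00}=\Omega_0^{\Lambda\otimes B}$. This is the Heisenberg representation attached to the finite space $\bar V\otimes(B^\vee/B)$. Since $J$ is perfect, it acts there by $\omega^{\otimes t}$, where $t=\dim B^\vee/B\le\dim W_0$.

The eigenspaces of $\Lambda\otimes B$ in $\Omega_0$ are the Heisenberg translates of $\Omega_{00}$. The annihilator of $\Lambda'\otimes B$ is $X\otimes W_0+\Lambda\otimes B^\vee$. So the vectors fixed by $\Lambda'\otimes B$ are spanned by the translates of $\Omega_{00}$ by $X\otimes W_0$. These translations commute with $J_x$. It follows that $\rho$ and $\omega^{\otimes t}$ have a common constituent on $J_x$.

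By Witt's theorem and Hensel's lemma, the image $\bar J_x$ of $J_x$ in $SU$ is the pointwise stabilizer of the reduction of $X\cap\Lambda$. (The determinant of a lift can be corrected using a vector of unit norm in $\Lambda'$.) Frobenius reciprocity now gives
$$\rho\subset\omega^{\otimes t}\otimes\mathbf C[SU/\bar J_x]\subset\omega^{\otimes t}\otimes\mathbf C[\bar V^a]=\omega^{\otimes(t+2a)}.\qquad\square$$

## 3. Automorphic spectrum

Write the eigenvalues of the Laplacian as $n^2-s^2$, with $s\in(0,n]\cup i\mathbf R$. The manifolds $M$ and $M_{\mathfrak p}$ are components of adelic quotients of $G$. An eigenfunction, extended by zero, is a sum of vectors in irreducible representations $\pi\subset L^2(G(F)\backslash G(\mathbf A))$. These are trivial at the compact real places and spherical at $v_0$, where their infinitesimal character is
$$\Big\{\frac s2,-\frac s2\Big\}\cup\Big\{\frac{n-2}2,\frac{n-4}2,\dots,-\frac{n-2}2\Big\}.\tag{3.0.1}$$

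**3.1. Arthur parameters.** Put $\langle d\rangle=\{\frac{d-1}2,\frac{d-3}2,\dots,-\frac{d-1}2\}$. To $\pi$ are attached unitary cuspidal representations $\tau_i$ of $\mathrm{GL}_{N_i}(\mathbf A_E)$ and integers $d_i\geq 1$, with $\sum N_id_i=N$. They have the following properties.

(a) For every Hecke character $\chi$ of $E$ and every large finite set of places $S$,
$$L^S(z,\pi\times\chi)=\prod_i\prod_{h\in\langle d_i\rangle}L^S(z+h,\tau_i\otimes\chi).$$

(b) Write the parameter of each $\tau_i$ at $v_0$ as a sum of characters $w^a\bar w^b$, with $a-b\in\mathbf Z$. The infinitesimal character of $\pi_{v_0}$ is the union of the sets $a+\langle d_i\rangle$.

(c) The representation $\bigoplus w^a\bar w^b\otimes\mathrm{Sym}^{d_i-1}$ of $\mathbf C^\times\times\mathrm{SL}_2$ is conjugate self-dual of sign $(-1)^n$.

For (a) and (b) see [Sh], and for (c) see [Mo] and [KMSW]. By Jacquet and Shalika [JS], we have $|\operatorname{Re}(a+b)|<1$. Moreover $L^S(z,\tau_i\otimes\chi)$, for unitary $\chi$, has no zero with $\operatorname{Re}z\ge1$ and no pole with $\operatorname{Re}z>1$.

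The proof of the next proposition is the argument given by Bergeron and Clozel [BC] for $\mathrm{SO}(n,1)$.

**3.2. Proposition.** *If $s$ is real and $s\ge1$, then $s\in n-2\mathbf Z_{\geq 0}$.*

*Proof.* Suppose not. Then $\pm s/2$ are the only entries of (3.0.1) outside $\frac n2+\mathbf Z$. Let $(a,b,d)$ be the summand that contributes $s/2$.

By (c) there is a second summand $(-b,-a,d)$. If $a+b\ne0$, this follows from self-duality. If $a+b=0$, the first summand has the wrong sign, so its multiplicity is even.

All $2d$ entries of these two summands lie outside $\frac n2+\mathbf Z$. Hence $d=1$ and $a=b=s/2$. This contradicts $|\operatorname{Re}(a+b)|<1$. $\square$

**3.3. Standard $L$-functions.** We use three further results.

(i) *The doubling integral* [PSR, Ya]. Integrating a Siegel Eisenstein series of $\mathrm U(N,N)$ against $\pi\otimes\pi^\vee$ gives
$$\frac{L^S(z+\frac12,\pi\times\chi)}{b^S(z,\chi)}\prod_{v\in S}Z_v(z).$$
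Here $b^S$ has no zero or pole for $\operatorname{Re}z>0$. The local data can be chosen so that $Z_v$ does not vanish at a given point. If $\chi$ has finite order and is not conjugate self-dual, the Eisenstein series is holomorphic for $\operatorname{Re}z>0$ [Ta].

(ii) *Non-vanishing of twists* [Ro]. Let $\eta$ be a unitary Hecke character. There are characters $\chi$ of finite order, unramified at any given finite set of primes, with $L(\frac12,\eta\chi)\neq0$.

(iii) *Poles and theta lifts* [BMM, §10]. Let $d>1$ be an integer and let $\chi$ be unitary. Suppose that $L^S(z,\pi\times\chi)$ has a pole at $z=\frac{d+1}2$ and is holomorphic to the right of it. Then, up to a twist, $\pi$ is a theta lift from a skew-Hermitian space of dimension $N-d$.

The use of a trivial zero in the next proof follows Luo, Rudnick and Sarnak [LRS].

**3.4. Proposition.** *The deck group $SU$ acts on the eigenspaces of $M_{\mathfrak p}$ with real $s>n-2j-2$ through representations of rank at most $2j$.*

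*Proof.* We have $n-2j-2\ge1$, so Proposition 3.2 gives $s\in\{n,n-2,\dots,n-2j\}$. In particular $s>N/2$. The value $s=n$ gives the constants, so assume $s<n$. Let $\pi$ be as above.

Let $\chi$ have finite order and not be conjugate self-dual. Take spherical data at $v_0$. With $\varphi_s$ the spherical function and $r$ the distance to the origin, we have, up to a factor without zeros or poles,
$$Z_{v_0}(z)=\int_{\mathbf B}(\cosh r)^{-2z-N}\varphi_s .$$
The function $\varphi_s$ is positive and $\asymp e^{(s-n)r}$, and large spheres have area $\asymp e^{2nr}$. So $Z_{v_0}(z)\to\infty$ as $z$ decreases to $\frac{s-1}2$. By (i),
$$L^S(s/2,\pi\times\chi)=0.\tag{3.4.1}$$

Suppose that $d_i\le s$ for all $i$. At $z=s/2$, every factor in 3.1(a) is then evaluated at a point $\geq1$, except for one factor at $\frac12$ for each $i$ with $d_i=s$. Since $s>N/2$, there is at most one such $i$, and $\tau_i$ is then a character $\eta$. By (3.4.1) this index exists, and $L(\frac12,\eta\chi)=0$ for all our $\chi$.

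Now choose $\chi_0$ of finite order, ramified at exactly one of two conjugate split primes. Apply (ii) to $\eta\chi_0$, with twists unramified at both primes. This gives a contradiction.

So some $d=d_i$ is at least $s+1$. Again $\tau_i$ is a character $\eta$, and all the other $d_l$ are smaller than $d$. Also $d<N$, because (3.0.1) has a repeated entry. By 3.1(a), the rightmost pole of $L^S(z,\pi\times\eta^{-1})$ is at $\frac{d+1}2$.

By (iii), the restriction of $\pi_{\mathfrak p}$ to $\mathrm{SU}(V_{\mathfrak p})$ is a quotient of a Weil representation with
$$\dim W=N-d\le n-s\le2j.$$
The deck action is the action of $J/J_1$, so Lemma 2.3 finishes the proof. $\square$

## 4. Dual polar graphs

**4.1.** Let $\mathcal X_N$ be the set of maximal isotropic subspaces of a Hermitian space of dimension $2N$ over $\mathbf F_{q^2}$. Two of them are adjacent if they meet in a hyperplane. A *point* is an isotropic line. Put $[m]=(q^{2m}-1)/(q^2-1)$, so that a vertex has $[N]$ points and $[N]$ hyperplanes.

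We use the following elementary facts [BCN, §9.4].

- A hyperplane of a vertex lies in exactly $q$ other vertices.
- A point outside a vertex $x$ lies in exactly one neighbour of $x$.
- Two distinct vertices have at most $q^2+1$ common neighbours.
- The vertices through a given point form a copy of $\mathcal X_{N-1}$.

For $A,B\subset\mathcal X_N$, let $e(A,B)$ be the number of adjacent pairs in $A\times B$. We estimate it by induction through the points, as Chowdhury and Patkós [CP] do for shadows in vector spaces.

**4.2. Lemma.** *For every integer $t$ with $2\le t\le N$,*
$$e(A,B)\le C\big(q^{t-1}|A|\,|B|^{1/t}+q^{2t-3}|B|\big).$$

*Proof.* Let $d_y$ be the number of neighbours in $A$ of $y\in B$. Then $\sum d_y(d_y-1)\le(q^2+1)|A|^2$. The case $t=2$ follows by Cauchy–Schwarz.

Let $t\ge3$ and $\tau>0$. For a point $p$, let $A_p$ and $B_p$ be the sets of vertices of $A$ and $B$ through $p$. Call $p$ *heavy* if $|B_p|>\tau$. There are at most $[N]|B|/\tau$ heavy points. We divide the adjacent pairs $(x,y)\in A\times B$ into three classes.

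*First class: more than a quarter of the points of $y$ are heavy.* Since $[N-1]\le[N]/9$, the vertex $y$ has at least $[N]/8$ heavy points outside $x$. For fixed $x$ these sets of points are disjoint. So the class has at most $8|A||B|/\tau$ elements.

*Second class: the pair is not in the first class, but at least half of the points of $x\cap y$ are heavy.* Take a random hyperplane of $y$. The events that it contains given points are pairwise negatively correlated. So its number of heavy points has mean and variance at most $[N-1]/4$. By Chebyshev's inequality, at most $4[N]/[N-1]\le8q^2$ hyperplanes are possible for $x\cap y$. The class has at most $8q^3|B|$ elements.

*Third class: the remaining pairs.* By the induction hypothesis in $\mathcal X_{N-1}$, their number is at most
$$\frac2{[N-1]}\sum_{p\text{ not heavy}}e(A_p,B_p)\le Cq^2\big(q^{t-2}\tau^{1/(t-1)}|A|+q^{2t-5}|B|\big).$$

Now take $\tau=q^{1-t}|B|^{1-1/t}$. $\square$

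Let $T$ be the adjacency operator, and put $\theta_r=q[N-r]-[r]$. All norms on finite sets are taken for counting measure.

**4.3. Proposition.** *Let $1\le r\le j$, and suppose that $T\phi=\theta_r\phi$. For every $A\subset\mathcal X_N$,*
$$\sum_A|\phi|^2\le C\big(|A|\,q^{-(N-r)^2}+q^{-9/8}\big)\|\phi\|^2.$$

It matters later that the second term is $o(1/q)$.

*Proof.* We may assume that $q$ is large. Put $\kappa=N-r\ge3r+4$ and $v=q^{\kappa^2}$, and normalize $\|\phi\|^2=v$. We have $\theta_r\ge q^{2\kappa-1}$, and the degree $q[N]$ of the graph is at most $2q^{2r}\theta_r$. For $i\in\mathbf Z$ set
$$A_i=\{2^i<|\phi|\le2^{i+1}\},\qquad m_i=4^i|A_i|/v\le1.$$

We claim that there is $i_0=i_0(n)>0$ such that $m_i<q^{-5/4}$ for all $i\ge i_0$. This suffices. Indeed, only $O(\log q)$ of these $A_i$ are non-empty, so together they carry at most $Cq^{-9/8}v$ of the mass. Off these sets, $|\phi|\le2^{i_0}$.

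Choose $i\ge i_0$ with $m_i$ maximal, and suppose that $m_i\ge q^{-5/4}$. Summing $\theta_r|\phi|\le T|\phi|$ over $A_i$ gives
$$\frac12\le\sum_{l\in\mathbf Z}\varepsilon_l,\qquad\varepsilon_l=\frac{2^{l-i}e(A_i,A_l)}{\theta_r|A_i|}.\tag{4.3.1}$$
Write $y=2^{|l-i|}$. If $l\ge i$, then $|A_l|\le y^{-2}|A_i|$ by maximality. If $l<i$, then $|A_l|\le y^24^{-i}v=y^2|A_i|/m_i$.

In both cases the bound on the degree gives $\varepsilon_l\le2q^{2r}/y$. So the terms with $y\ge q^{2r+1/2}$ contribute $O(q^{-1/2})$.

For any other term, choose the integer $a\in[0,r]$ with $q^{2a-3/2}\le y<q^{2a+1/2}$, and put $t=\kappa-a$. Then
$$q^{t-1}v^{1/t}\le q^{a^2/t}\theta_r,\qquad q^{2t-3}\le q^{-2a-2}\theta_r.$$
Apply Lemma 4.2 to $(A_i,A_l)$ if $l<i$, and to $(A_l,A_i)$ if $l\ge i$. In both cases
$$\varepsilon_l\le C\Big(4^{-i/t}\,q^{a^2/t}\,y^{-1+2/t}+\frac{y\,q^{-2a-2}}{m_i}\Big).$$

We have $q^{a^2}\le y^{2a}$ and $(2a+2)/t\le(r+1)/(r+2)$. So the first terms are dominated by a geometric series, with sum $O(4^{-i_0/N})$. The second terms have sum $O(q^{-3/2}/m_i)=O(q^{-1/4})$. For large $i_0$ and $q$ this contradicts (4.3.1). $\square$

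**4.4. Incidence operators.** For an isotropic subspace $Z$ of dimension $l$, let $1_Z$ be the indicator function of the vertices containing $Z$. The first two facts of 4.1 give
$$T1_Z=\theta_l1_Z+\sum_{Z'}1_{Z'},$$
where $Z'$ runs over the hyperplanes of $Z$.

Let $W_l$ be the symmetric operator whose kernel at $(x,y)$ is the number of $l$-dimensional subspaces of $x\cap y$. Then $W_N=1$, and
$$(T-\theta_l)W_l=[N-l+1]\,W_{l-1}.\tag{4.4.1}$$
For $l>r$ we have $\theta_r-\theta_l=[l-r](q^{2(N-l)+1}+q^{2r})$. So, for $r\le j$, the operator $W_r$ acts on the $\theta_r$-eigenspace by the scalar
$$w_r=\prod_{i=0}^{N-r-1}(q^{2i+1}+q^{2r})\le Cq^{(N-r)^2+r^2}.\tag{4.4.2}$$

## 5. Representations of small rank

**5.1. Lemma.** *Let $1\le r\le j$. If an irreducible representation $\rho$ of $U$ occurs in $\mathbf C[\bar V^r]$ with multiplicity $m_\rho>0$, then*
$$m_\rho/\dim\rho\ge c\,q^{4r^2-2rN}.$$

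*Proof.* Restrict the Weil representation of $\mathrm U_{2rN}(\mathbf F_q)$ to $U\times U'$, where $U'=\mathrm U_{2r}(\mathbf F_q)$. On $U$ it is $\mathbf C[\bar V^r]$. The trace of $g\in U'$ has modulus $q^{N\dim\ker(g-1)}$.

Choose an irreducible representation $\sigma$ of $U'$ such that $\rho\otimes\sigma$ occurs. Then $m_\rho\ge\dim\sigma$. Also $\dim\rho$ is at most the multiplicity of $\sigma$, so
$$\dim\rho\le\frac{\dim\sigma}{|U'|}\sum_{g\in U'}q^{N\dim\ker(g-1)}.$$

There are $O(q^{i(4r-i)})$ elements $g$ with $g-1$ of rank $i$. Indeed, there are $O(q^{2i(2r-i)})$ possible fixed spaces, and each has a pointwise stabilizer of order $O(q^{i^2})$. Since $N\ge4r$, the sum is $O(q^{2rN})$. Finally $|U'|\asymp q^{4r^2}$. $\square$

Let $Q$ be the orthogonal projection of $\ell^2(SU)$ onto the isotypic components of rank at most $2j$.

**5.2. Proposition.** *If $h\in\ell^2(SU)$ is supported on a set $A$, then*
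$$\|Qh\|^2\le C\big(|A|\,q^{-k(k+2)}+q^{-1/8}\big)\|h\|^2.$$

The indicator function of $\mathrm{SU}_{k+1}(\mathbf F_q)$ shows that the first term cannot be improved.

*Proof.* Let $\mathcal F_m\subset\ell^2(U)$ be the span of the matrix coefficients of $\omega^{\otimes m}$. Put $\beta=|A|q^{-(k+1)^2}+q^{-9/8}$. We first show that
$$\sum_A|f|^2\le C\beta\|f\|^2\qquad(f\in\mathcal F_m,\ m\le2j).\tag{5.2.1}$$

It is enough to treat $m=2j$. To see this, take a unit vector $e$ and consider $g\mapsto f(g)\,\omega^{\otimes(2j-m)}(g)e$. This function has the same pointwise norm as $f$, and its coordinates lie in $\mathcal F_{2j}$.

The spaces $\mathcal F_{2r}$ increase with $r$, and (5.2.1) is clear for constants. So we may assume that $f\in\mathcal F_{2r}$ is orthogonal to $\mathcal F_{2r-2}$, with $1\le r\le j$.

Embed $U$ in $\mathcal X_N$ by sending each element to its graph in $\bar V\oplus(-\bar V)$. The compression of $W_r$ to $\ell^2(U)$ is convolution with the permutation character on linearly independent $r$-tuples, divided by $|\mathrm{GL}_r(\mathbf F_{q^2})|$. A representation $\rho$ that contributes to $f$ does not occur in $\mathbf C[\bar V^{r-1}]$, so it does not occur on the dependent tuples. By Lemma 5.1 and (4.4.2), the compression acts on its isotypic component by the scalar
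$$\frac{|U|\,m_\rho}{|\mathrm{GL}_r(\mathbf F_{q^2})|\dim\rho}\ge c\,q^{(N-r)^2+r^2}\ge c\,w_r.$$

Hence there is $f_1\in\mathcal F_{2r}$, orthogonal to $\mathcal F_{2r-2}$, such that $\phi=W_rf_1$ restricts to $f$ on $U$ and $\|f_1\|\le Cw_r^{-1}\|f\|$. Here $f_1$ is extended by zero to $\mathcal X_N$.

If $\dim Z=r-1$, the restriction of $1_Z$ to $U$ lies in $\mathcal F_{2r-2}$. Thus $W_{r-1}f_1=0$, and (4.4.1) gives $T\phi=\theta_r\phi$. Moreover
$$\|\phi\|^2=\langle W_r\phi,f_1\rangle=w_r\langle f,f_1\rangle\le C\|f\|^2.$$
Since $N-r\ge k+1$, Proposition 4.3 gives (5.2.1).

Now extend $h$ by zero to $U$. By (5.2.1) and duality, its projection onto $\mathcal F_m$ has squared norm at most $C\beta\|h\|^2$. The same holds for $\chi\mathcal F_m$, where $\chi$ is any of the $q+1$ characters of $U/SU$, because $\chi h=h$.

Every function in the image of $Q$, extended by zero, lies in the sum of the spaces $\chi\mathcal F_m$ with $m\le 2j$. The projections onto these spaces commute. Hence $\|Qh\|^2\le Cq\beta\|h\|^2$. $\square$

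## 6. Growth of stationary varifolds

In this section $M$ is any closed quotient of $\mathbf B$, and $D$ and $k$ are as in Theorem 1.3. Let $\Sigma$ be a non-zero stationary integral $D$-varifold in $M$. Let $\mu$ be its weight measure and $\tilde\mu$ the lift of $\mu$ to $\mathbf B$. We refer to [Si] for varifolds.

**6.1.** Put $H_R\mu(x)=\tilde\mu(B(\tilde x,R))$, where $\tilde x$ is a lift of $x$. Define $H_R$ on functions in the same way, by integration over balls. Set
$$f=H_1\mu,\qquad I(R)=\int_MH_R\mu\,d\mu,\qquad\alpha=2k-2\le D-1.$$
Fubini's theorem gives
$$cI(1)\le\|f\|^2\le CI(2),\qquad H_R\mu\le CH_{R+1}f,\qquad I(R)\le C\langle H_{R+1}\mu,f\rangle.\tag{6.1.1}$$
The monotonicity formula ([An]; see [FL] for varifolds) gives
$$H_1\mu\ge c\ \text{ on }\operatorname{supp}\mu,\qquad I(R)\ge ce^{\alpha R}I(2)\quad(R\ge3).\tag{6.1.2}$$

Let $P$ be the projection of $L^2(M)$ onto the eigenspaces with real $s>\alpha-n=n-2j-2$.

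**6.2. Proposition.** *We have $\|Pf\|\ge c\|f\|$.*

*Proof.* Suppose that $\|Pf\|\le e^{-2nR_0}\|f\|$. We must bound $R_0$ in terms of $n$.

On each eigenspace, $H_R$ acts by the integral of $\varphi_s$ over a ball of radius $R$. This is always $O(e^{2nR})$. On the kernel of $P$ it is $O(e^{\alpha R})$, because there $|\varphi_s|\le\varphi_{\alpha-n}$ and $\alpha-n\ge1$. By (6.1.1) and (6.1.2),
$$\|H_R\mu\|\le Ce^{\alpha R}\|f\|,\qquad I(R)\asymp e^{\alpha R}\|f\|^2\qquad(3\le R\le R_0+C).\tag{6.2.1}$$

Consider triples $(x,\Pi,y)$, where $x,y\in\mathbf B$ and $\Pi$ is a $D$-plane at $x$. The product $\tilde\Sigma\otimes\tilde\mu$ defines a measure $\nu$ on these triples modulo $\pi_1(M)$. Let $r=d(x,y)$, so that $\nu(r<R)=I(R)$. Let $u$ be the gradient of $r$ in $x$. Let $a$ and $b$ be the squared lengths of the projections of $u$ and $iu$ on $\Pi$.

*Step 1: $b$ is small on average.* In $\mathbf B$ we have
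$$\operatorname{div}_\Pi u=(D-a)\coth r+b\tanh r.$$
Let $\chi$ be a smooth cutoff, equal to $1$ on $[2,R_0]$, supported in $[1,R_0+1]$, and with $|\chi'|\le2$. Since $a\le1$ and $\alpha\le D-1$,
$$\operatorname{div}_\Pi\big(e^{-\alpha r}\chi(r)u\big)\ge e^{-\alpha r}\big(\chi\,b\tanh r-|\chi'|\big).$$
For each $y$, stationarity says that the left side has integral zero against $\tilde\Sigma$. Integrating over $y$ and using (6.2.1), we get
$$\int_{2\le r\le R_0}b\,e^{-\alpha r}\,d\nu\le C\|f\|^2.\tag{6.2.2}$$

*Step 2: $b$ is not small for most triples.* Let $\ell\ge3$ and $2\ell\le R\le R_0$. Call a triple *bad* if $r\ge\ell$ and $b<e^{-4\ell}$.

Fix $(x,\Pi)$. For a bad triple, the direction from $x$ to $y$ is within $e^{-2\ell}$ of the subspace $i\Pi^\perp$. This subspace has dimension $2n-D\le2j+1$. So these directions are covered by $Ce^{4j\ell}$ caps of radius $Ce^{-2\ell}$.

Let $x_m$ be the point at distance $\ell$ from $x$ in the direction of the centre of the $m$-th cap. Since the curvature is at least $-4$, the segment $[x,y]$ passes within distance $C$ of some $x_m$. Then $y$ is within $R'=R-\ell+C$ of every point of $B(x_m,1)$, provided $r<R$.

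Put $g=H_{R'}\mu$. By Cauchy–Schwarz, the $\tilde\mu$-measure of the bad $y$ with $r<R$ is at most
$$C\int_{\bigcup_mB(x_m,1)}g\le Ce^{2j\ell}\,H_{\ell+1}(g^2)(x)^{1/2}.$$
We have $H_{\ell+1}(g^2)(x)\le H_{\ell+2}(g^2)(x')$ whenever $d(x,x')<1$. Therefore
$$\int H_{\ell+1}(g^2)^{1/2}d\mu\le C\int_M H_{\ell+2}(g^2)^{1/2}f\le Ce^{n\ell}\|g\|\,\|f\|.$$
Now $2j+n-\alpha=4j+2-n\le-1$. So (6.2.1) gives
$$\nu(\text{bad},\ r<R)\le Ce^{-\ell}e^{\alpha R}\|f\|^2.$$
The same bound holds for $\nu(r<\ell)$.

Fix $\ell$ large in terms of $n$. The lower bound in (6.2.1) then yields
$$\nu\big(\ell\le r<R,\ b\ge e^{-4\ell}\big)\ge ce^{\alpha R}\|f\|^2\qquad(2\ell\le R\le R_0).$$

*Step 3.* Multiply this inequality by $\alpha e^{-\alpha R}$ and integrate over $2\ell\le R\le R_0$. We find that the left side of (6.2.2) is at least $ce^{-4\ell}(R_0-2\ell)\|f\|^2$. This bounds $R_0$. $\square$

## 7. Systoles of congruence covers

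**7.1. Proof of Theorem 1.5.** Take $k=n$, which is allowed because $n\ge3$. By Proposition 3.2, $P$ is the projection onto the constants. By (6.1.1), (6.1.2) and Proposition 6.2,
$$\mu(M)\le C\|f\|^2\le C\|Pf\|^2\le C\,\frac{\mu(M)^2}{\operatorname{vol}(M)}.$$
All the constants depend only on $n$. $\square$

From now on constants may depend on $M$.

**7.2. Proof of Theorem 1.3.** Apply §6 to a varifold in $M_{\mathfrak p}$. Each fibre of $M_{\mathfrak p}\to M$ is a copy of $SU$, so $Q$ acts on $L^2(M_{\mathfrak p})$ fibre by fibre. Proposition 3.4 says that $P\le Q$.

If $f(x)\ne0$, then $H_2\mu(x)\ge c$ by (6.1.2). On the other hand, the sum of $H_2\mu$ over the fibre above $\Gamma x_0$ equals
$$\int_{M_{\mathfrak p}}\#\{\gamma\in\Gamma:d(\gamma x_0,\tilde y)<2\}\,d\mu(y)\le C\mu(M_{\mathfrak p}).$$
So $f$ is non-zero at no more than $C\mu(M_{\mathfrak p})$ points of each fibre.

Apply Proposition 5.2 on each fibre and integrate over $M$. Together with Proposition 6.2, this gives
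$$c\|f\|^2\le\|Pf\|^2\le\|Qf\|^2\le C\big(\mu(M_{\mathfrak p})\,q^{-k(k+2)}+q^{-1/8}\big)\|f\|^2.$$
The theorem follows for large $q$. For the remaining primes it is enough that $\mu(M_{\mathfrak p})\ge c$, and this follows from the count on fibres because $f\ne0$. $\square$

**7.3. Proof of Theorem 1.2.** Every non-zero homology class contains a mass-minimizing integral cycle, and the associated varifold is stationary [Fe]. The same holds modulo any integer. So the lower bound follows from Theorem 1.3.

For the upper bound, choose a subspace $V'\subset V$ of signature $(k,1)$ at $v_0$. It defines a totally geodesic ball $\mathbf B'\subset\mathbf B$ and a closed manifold $Y=(\Gamma\cap\mathrm{SU}(V'))\backslash\mathbf B'$, immersed in $M$. Its principal congruence cover $Y_{\mathfrak p}$ has degree $O(q^{k(k+2)})$ and is immersed in $M_{\mathfrak p}$. Let $\Theta$ be the Kähler form.

If $D=2k$, the cycle $Y_{\mathfrak p}$ is non-zero in homology because $\int_{Y_{\mathfrak p}}\Theta^k>0$.

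If $D=2k-1$, then $M$ carries a non-zero holomorphic $1$-form $\zeta$, since $b_1(M)>0$. The rational subspaces $V'$ are dense, so we may choose one with $\zeta|_Y\ne0$. Then
$$\int_Y\operatorname{Re}\zeta\wedge\operatorname{Im}\zeta\wedge\Theta^{k-1}\ne0.$$
So the closed form $\operatorname{Re}\zeta\wedge\Theta^{k-1}$ has a non-zero period on some integral $(2k-1)$-cycle in $Y$. The full preimage of this cycle in $Y_{\mathfrak p}$ has volume $O(q^{k(k+2)})$. Its period is still non-zero, and the form is pulled back from $M_{\mathfrak p}$. Hence its class in $M_{\mathfrak p}$ is non-zero. $\square$

**7.4. Proof of Corollary 1.4.** A complex subvariety is a stationary integral varifold, and its canonical degree is a fixed multiple of its volume. Theorem 1.3 gives the lower bound, and the image of $Y_{\mathfrak p}$ gives the upper bound. $\square$

## References

[An] M. Anderson, Complete minimal varieties in hyperbolic space, *Invent. Math.* 69 (1982).

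[AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, Local intertwining relations and co-tempered A-parameters of classical groups, arXiv:2410.13504.

[BW] M. Belolipetsky, S. Weinberger, Growth of k-dimensional systoles in congruence coverings, arXiv:2302.03196.

[BC] N. Bergeron, L. Clozel, Quelques conséquences des travaux d'Arthur pour le spectre et la topologie des variétés hyperboliques, *Invent. Math.* 192 (2013).

[BMM] N. Bergeron, J. Millson, C. Mœglin, The Hodge conjecture and arithmetic quotients of complex balls, *Acta Math.* 216 (2016); numbering as in arXiv:1306.1515.

[BCN] A. Brouwer, A. Cohen, A. Neumaier, *Distance-regular graphs*, Springer, 1989.

[CP] A. Chowdhury, B. Patkós, Shadows and intersections in vector spaces, *J. Combin. Theory Ser. A* 117 (2010).

[EKL] S. Evra, G. Kindler, N. Lifshitz, Polynomial Bogolyubov for special linear groups via tensor rank, preprint, 2024.

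[Fe] H. Federer, *Geometric measure theory*, Springer, 1969.

[FL] M. Frączyk, B. Lowe, Minimal submanifolds and waists of locally symmetric spaces, arXiv:2412.01510.

[Ge] P. Gérardin, Weil representations associated to finite fields, *J. Algebra* 46 (1977).

[Gr] M. Gromov, Systoles and intersystolic inequalities, *Sémin. Congr.* 1, Soc. Math. France, 1996.

[GH] S. Gurevich, R. Howe, Rank and duality in representation theory, *Jpn. J. Math.* 15 (2020).

[GL] L. Guth, A. Lubotzky, Quantum error correcting codes and 4-dimensional arithmetic hyperbolic manifolds, *J. Math. Phys.* 55 (2014).

[HD] C. Halleck-Dubé, The weighted fundamental lemma for non-split groups, arXiv:2611.26750.

[HT] J.-M. Hwang, W.-K. To, Volumes of complex analytic subvarieties of Hermitian symmetric spaces, *Amer. J. Math.* 124 (2002).

[JS] H. Jacquet, J. Shalika, A non-vanishing theorem for zeta functions of $\mathrm{GL}_n$, *Invent. Math.* 38 (1976); On Euler products and the classification of automorphic representations I, *Amer. J. Math.* 103 (1981).

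[KMSW] T. Kaletha, A. Mínguez, S. W. Shin, P.-J. White, Endoscopic classification of representations: inner forms of unitary groups, arXiv:1409.3731.

[Ka] D. Kazhdan, Some applications of the Weil representation, *J. Analyse Math.* 32 (1977).

[KMS] S. Khot, D. Minzer, M. Safra, Pseudorandom sets in Grassmann graph have near-perfect expansion, *Ann. of Math.* 198 (2023).

[LRS] W. Luo, Z. Rudnick, P. Sarnak, On Selberg's eigenvalue conjecture, *Geom. Funct. Anal.* 5 (1995).

[MVW] C. Mœglin, M.-F. Vignéras, J.-L. Waldspurger, *Correspondances de Howe sur un corps p-adique*, Lecture Notes in Math. 1291, 1987.

[Mo] C. P. Mok, Endoscopic classification of representations of quasi-split unitary groups, *Mem. Amer. Math. Soc.* 235 (2015).

[PSR] I. Piatetski-Shapiro, S. Rallis, L-functions for the classical groups, in Lecture Notes in Math. 1254, 1987.

[Ro] D. Rohrlich, Nonvanishing of L-functions for GL(2), *Invent. Math.* 97 (1989).

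[Sh] S. W. Shin, Weak transfer from classical groups to general linear groups, *Essential Number Theory* 3 (2024).

[Si] L. Simon, *Lectures on geometric measure theory*, Australian National University, 1983.

[Ta] V. Tan, Poles of Siegel Eisenstein series on U(n,n), *Canad. J. Math.* 51 (1999).

[Ya] S. Yamana, L-functions and theta correspondences, *Invent. Math.* 196 (2014).
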